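# Anomalous scaling in the Kraichnan model, and a saturation transition at ξ = 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary passive scalar of the Kraichnan model is intermittent in every dimension $d\ge2$ and for every roughness exponent $0<\xi<2$. The structure-function exponents $\zeta_p$ exist, do not depend on the forcing, and satisfy $\zeta_p<p\zeta_2/2$ for all $p>2$. They grow at most logarithmically in $p$, and they are bounded if and only if $\xi>1$. We also prove the formula of Bernard, Gawędzki and Kupiainen for $\zeta_p$ to first order in $\xi$.

## 1. Introduction

The Kraichnan model [1] is the equation
$$\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta+f\qquad\text{on }\mathbb R^d,\quad d\ge 2.$$
The fields $u$ and $f$ are independent, centered, Gaussian and white in time. The forcing has spatial covariance $\chi(x-y)$, where $\chi\in C_c^\infty$ is nonzero and positive definite. The velocity is incompressible, and $u(x)-u(y)$ has covariance $2D(x-y)$, where
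$$D(x)=|x|^\xi\Big[\Big(1+\frac{\xi}{d-1}\Big)I-\frac{\xi}{d-1}\frac{x\otimes x}{|x|^2}\Big],\qquad 0<\xi<2 .$$
As in Hakulinen [2], we consider the stationary state at $\kappa=0$ with no cutoffs in the velocity. It is constructed in §2. Its structure functions are
$$S_p(z)=\mathbb E|\theta(x+z)-\theta(x)|^p .$$
Dimensional analysis predicts $S_p(z)\approx|z|^{p(2-\xi)/2}$ for small $z$. Kraichnan [3] conjectured that this fails for $p>2$. This *anomalous scaling* is the main reason the model has been studied.

**Previous results.** Anomalous exponents were computed by formal perturbation theory for small $\xi$ in [4, 5] and for large $d$ in [6]. They are supported by simulations [7, 8]. Instanton calculations [9, 10] and simulations [11] led to the conjecture that the exponents *saturate*, that is, stay bounded as $p\to\infty$.

On the rigorous side, Eyink and Xin [12] solved the equations for the correlation functions in $L^2$. Hakulinen [2] proved pointwise bounds on all stationary correlation functions. Le Jan and Raimond [13] constructed the Lagrangian flow. Anomalous dissipation and sharp regularity at the level of second moments were established in [14–16]. Intermittency has been proved for a specially constructed velocity field [17]. For the Kraichnan model, to my knowledge, anomalous scaling has not been proved for any $d$, $\xi$ or $p$.

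**Theorem.** *Let $d\ge2$ and $0<\xi<2$. There is a concave nondecreasing function $p\mapsto\zeta_p$ on $[1,\infty)$, depending only on $d$ and $\xi$, with the following properties.*

**(a) Universality.** *For every $\chi$, $p\ge1$ and $\varepsilon>0$ there are $c,C>0$ such that*
$$c|z|^{\zeta_p}\le S_p(z)\le C|z|^{\zeta_p-\varepsilon}\qquad(0<|z|\le1).$$
*Moreover $S_2(z)\asymp|z|^{2-\xi}$.*

**(b) Anomalous scaling.** *The number $\delta=\zeta_1-\zeta_2/2$ is strictly positive, and*
$$\zeta_p\le \tfrac p2(2-\xi)-\delta(p-2)\qquad(p\ge2).$$
*In particular, the flatness satisfies $S_4(z)/S_2(z)^2\ge c|z|^{-2\delta}$ for $0<|z|\le1$.*

**(c) Logarithmic bound.** *$\zeta_p\le C\log p$ for $p\ge2$, with $C=C(d,\xi)$.*

**(d) Saturation.** *If $\xi>1$, then $\sup_p\zeta_p<\infty$.*

**(e) Non-saturation.** *If $\xi\le1$, then $\zeta_p\to\infty$, and $\theta$ has a locally Hölder continuous version.*

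**(f) Small $\xi$.** *For fixed $d$ and real $p\ge2$,*
$$\zeta_p=\frac p2(2-\xi)-\frac{p(p-2)}{2(d+2)}\,\xi+o(\xi)\qquad(\xi\to0).$$

The law for $S_2$ is classical, and the rest is new. Part (f) is the prediction of [4, 5]. Part (d) proves the saturation conjecture for $\xi>1$, which includes the Kolmogorov value $4/3$. Part (e) disproves it for $\xi\le1$. The proof gives no explicit value of $\delta$, and we do not treat velocities with a finite integral scale.

**Method.** Given the velocity, $\theta(x)-\theta(y)$ is Gaussian. Its variance is determined by the evolution of the dipole $\delta_x-\delta_y$ under the flow. The key step, Lemma 4, says that all reasonable measures of the size of this evolved dipole have comparable moments. One such measure is the square root of a martingale. Another is the expected one-step loss of that square root. Comparing the two gives (b).

The transition at $\xi=1$ occurs because eddies of size $\ell$ move fluid at speed $\ell^{\xi-1}$. For $\xi>1$ the two halves of a dipole can stay disjoint, while for $\xi\le1$ they overlap immediately.

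**Notation.** We put $\gamma=2-\xi$ and write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$. Balls $B(x,r)$ are closed, and $\varphi_\varepsilon$ is a radial mollifier supported in $B(0,\varepsilon)$. Unless stated otherwise, constants may depend on $d,\xi,\chi$ and the moment exponents.

## 2. The model

### 2.1 The flow of kernels

Let $\Pi_k=I-k\otimes k/|k|^2$. There is $c_\xi>0$ such that
$$D(x)=c_\xi\int(1-\cos k\cdot x)\,\Pi_k\,|k|^{-d-\xi}dk. \tag{1}$$
Let $\widehat W(t,dk)$ be the Gaussian spectral measure, Brownian in $t$, with covariance density $c_\xi\Pi_k|k|^{-d-\xi}$. Put
$$W(t,x)=\int\big(e^{ik\cdot x}-1_{|k|\le1}\big)\widehat W(t,dk).$$
The subtracted term is constant in $x$, so it only fixes a frame of reference. The matrix $A(x)=\operatorname{Cov}W(1,x)$ is smooth, uniformly positive, $O(d)$-covariant and bounded by $C(1+|x|^2)$.

For $N\ge1$ let $W^N$ be the part of $W$ with $|k|\le N$. The remainder $(W-W^N)(1,x)$ has covariance $2\kappa_NI$, where $\kappa_N=\kappa_1N^{-\xi}$. With an independent Brownian motion $\beta$, consider
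$$dX=W^N(dt,X)+\sqrt{2\kappa_N}\,d\beta. \tag{2}$$
The theory of smooth stochastic flows [18] applies. The Itô and Stratonovich forms agree, since $W^N$ and $A$ are divergence free. Let $K^N_{s,t}(x,\cdot)$ be the law of $X_t$ given $W$, when $X_s=x$.

Let $N'>N$, and let $X$ solve (2) with cutoff $N'$. By Lévy's characterization, $\int(W^{N'}-W^N)(dt,X)+\sqrt{2\kappa_{N'}}\beta$ is a Brownian motion of variance $2\kappa_N$ independent of $W^N$. Hence $\mathbb E[K^{N'}_{s,t}\mid W^N]=K^N_{s,t}$.

By martingale convergence, $K^N_{s,t}(x,\cdot)$ converges weakly, almost surely, to a random measure $K_{s,t}(x,\cdot)$. The limit has mass one, because $\mathbb EK^N_{s,t}(x,\cdot)$ does not depend on $N$. We take a jointly measurable version and write $K_t=K_{0,t}$. This construction follows the filtering idea of [13].

**Lemma 1.**

- **(K1)** *$K_{s,t}$ depends only on the increments of $W$ on $[s,t]$ and has the law of $K_{t-s}$. For each finite measure $\nu$ and $s\le t\le t'$, almost surely $\nu K_{s,t'}=\nu K_{s,t}K_{t,t'}$.*
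- **(K2)** *$\mathbb EK_t$ is the transition kernel of the diffusion with generator $\frac12A:\nabla^2$.*
- **(K3)** *Under $\mathbb E[K_t(x,\cdot)\otimes K_t(y,\cdot)]$, the difference of the two points has the law of $R^z_t$, where $z=x-y$. Here $R^z$ is a continuous martingale started at $z$ with $d\langle R\rangle=2D(R)dt$, and $2\gamma^{-2}|R|^\gamma$ is a squared Bessel process of dimension $2d/\gamma>2$.*
- **(K4)** *Let $\mathcal Sx=\lambda Ox+z$, with $\lambda>0$ and $O\in O(d)$. For finite signed measures $\nu_1,\dots,\nu_l$, the processes $((\mathcal S_*\nu_i)K_{\lambda^\gamma t})_i$ and $(\mathcal S_*(\nu_iK_t))_i$ have the same finite-dimensional distributions, modulo a common translation at each time.*

*Proof.* The two sides of the identity in (K1) have the same conditional expectation given $W^N$, for every $N$. The rest of (K1), and (K2), hold for each $K^N$ and pass to the limit.

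Let $D^N$ be $2\kappa_NI$ plus the integral (1) restricted to $|k|\le N$. The separations of several solutions of (2), with independent $\beta$'s, have generator
$$-\sum_{i<j}D^N(x_i-x_j):\nabla_i\nabla_j .$$
We have $|D^N-D|\le2\kappa_N$ and $D^N\ge2\kappa_NI$, hence $D^N\ge D/2$.

For two particles the separation processes are tight, and any limit is a martingale with the stated bracket. Since $D^N$ is divergence free, the radial generator is $r^{1-d}\partial_r(r^{d-1}b_N\partial_r)$, where $b_N\to r^\xi$ and $b_N\ge r^\xi/2$. Put $g_N(r)=\gamma\int_0^r s\,b_N(s)^{-1}ds$. Along the process, $g_N$ has drift $\gamma d$ and bracket rate $2\gamma^2r^2/b_N$. Locally uniformly, $g_N\to r^\gamma$ and the bracket rate tends to $2\gamma^2r^\gamma$. This proves (K3).

For (K4), it suffices to treat probability measures and, by (K1), a single time. Given $W$, draw an infinite independent sample from each $\nu_iK_t$. The differences of the sample points determine these measures up to a common translation. The law of finitely many differences is the limit of the corresponding law for $K^N$. The claim now follows from $D^{N/\lambda}(\lambda Ox)=\lambda^\xi OD^N(x)O^T$. ∎

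Standard facts on squared Bessel processes [19, Ch. XI] and the Burkholder–Davis–Gundy (BDG) inequality give
$$\mathbb E|R_t^z|^\gamma=|z|^\gamma+t\gamma d,\qquad \sup_{t\le1}\|R^z_t-z\|_q\le C(1+|z|^{\xi/2}),\qquad \mathbb P(|R^z_t|\le\rho)\le C\rho^dt^{-d/\gamma}. \tag{3}$$
The Bessel transition density also gives $\mathbb E(\varphi_\varepsilon*\varphi_\varepsilon)(R_t^z)\to c\,t^{-d/\gamma}e^{-|z|^\gamma/(\gamma^2t)}$ as $\varepsilon\to0$. By Plancherel's theorem and Fatou's lemma (compare [16]), the kernels have densities and
$$\mathbb E\|\delta_xK_t\|_{L^2}^2\le Ct^{-d/\gamma},\qquad \mathbb E\|(\delta_x-\delta_y)K_1\|^2_{L^2}\le C|x-y|^\gamma. \tag{4}$$

We also use Khasminskii's lemma. Let $g\ge0$ be a functional such that $\mathbb E\int_0^Tg(\nu K_t)dt\le\alpha$ for all probability measures $\nu$. Expanding the power over ordered times and using (K1) gives
$$\mathbb E\Big(\int_0^Tg(\nu K_t)\,dt\Big)^n\le n!\,\alpha^n. \tag{5}$$

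### 2.2 The scalar

Define
$$\|\nu\|_\chi^2=\iint\chi(x-y)\,\nu(dx)\nu(dy),\qquad U(\nu)=\Big(\int_0^\infty\|\nu K_t\|_\chi^2\,dt\Big)^{1/2}.$$
Then $U$ is a random seminorm. Since $d>\gamma$, (3) and (5) give
$$\|U(\nu)\|_p\le C\,|\nu|(\mathbb R^d). \tag{6}$$
The stationary scalar is
$$\theta(x)=\int_0^\infty\!\!\int K_t(x,dy)\,f(-t,y)\,dt ,$$
understood as a Wiener integral given $W$. By (6) it has all moments.

Replacing $K$ by $K^N$ gives the Feynman–Kac formula for the stationary solution $\theta^N$, at time zero, with diffusivity $\kappa_N$ and velocity $u(-t,x)=-\partial_tW^N(t,x)$. Since $\theta^N=\mathbb E[\theta\mid W^N,f]$, we have $\theta^N(x)\to\theta(x)$ in every $L^p$, $p<\infty$.

This is the state studied in [2]. Indeed, by (K3), particles started at distinct points never collide, and the operator $M_n$ of [2] has smooth coefficients away from collisions. Their separations therefore form the unique diffusion generated by $-M_n$. Wick's formula and (K1) then give the recursion that defines the correlation functions in [2].

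Conditional Gaussianity gives
$$S_p(x-y)=c_p\,\mathbb E\,U(\delta_x-\delta_y)^p, \tag{7}$$
where $c_p$ is the $p$-th absolute moment of a standard Gaussian variable.

### 2.3 Adding a drift

Call a vector field $h\in C_c^\infty$ *admissible* if it is divergence free and odd. Let $\Psi$ denote its time-one map.

**Lemma 2.** *Let $h$ be admissible and $0<\tau\le1$. The law $\mathbb Q$ of $W+(t\wedge\tau)h/\tau$ is equivalent to $\mathbb P$, and $\|d\mathbb Q/d\mathbb P\|_q=e^{(q-1)C_h/\tau}$. Moreover, $\mathbb E_{\mathbb Q}K_\tau(x,\cdot)$ is the law of $Y_1$, where*
$$dY=h(Y)\,ds+\sqrt{\tau A(Y)}\,d\beta,\qquad Y_0=x, \tag{8}$$
*and $\mathbb E|Y_1-\Psi(x)|\le C\sqrt\tau\,(1+|x|)$.*

*Proof.* Oddness gives $\int_{|k|\le1}\hat h=0$, so shifting $\widehat W$ by the Fourier transform of $h$ shifts $W$ by $h$. Since $\int|\hat h|^2|k|^{d+\xi}dk<\infty$, the Cameron–Martin theorem applies. Under $\mathbb Q$, equation (2) acquires the drift $h_N/\tau$. Here $h_N$ is the Fourier truncation of $h$, and $\sup|h_N-h|\le C/N$. Let $N\to\infty$ and rescale time to obtain (8). The last bound follows from Gronwall's inequality. ∎

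## 3. Dipoles

Let $\mathcal M$ be the space of finite signed measures with total mass zero and finite second moment. For $\nu\in\mathcal M$ put
$$v(\nu)=|\nu|(\mathbb R^d),\qquad m(\nu)=\min_z\int|x-z|^2\,|\nu|(dx),\qquad w=v+m,\qquad P(\nu)=\int x\,\nu(dx).$$
These quantities are translation invariant. With $\hat\nu(k)=\int e^{ik\cdot x}\nu(dx)$, we have
$$|\hat\nu(k)|\le\min(1,|k|)\,w(\nu). \tag{9}$$
Every nonzero $\nu\in\mathcal M$ is a mixture of dipoles:
$$\nu=\int(\delta_x-\delta_y)\,d\pi,\qquad \pi=\frac{\nu^+\otimes\nu^-}{\nu^+(\mathbb R^d)},\qquad \int d\pi=\frac{v(\nu)}2,\qquad\int|x-y|^2d\pi\le2m(\nu). \tag{10}$$

Write $\mu_t^r=(\delta_x-\delta_y)K_t$, where $|x-y|=r$. For $p\ge1$ set
$$a(r)=a_p(r)=\|v(\mu^r_1)\|_p,\qquad b(r)=\|m(\mu_1^r)\|_p.$$
By (K4),
$$\|v(\mu_t^r)\|_p=a(rt^{-1/\gamma}),\qquad\|m(\mu^r_t)\|_p=t^{2/\gamma}b(rt^{-1/\gamma}). \tag{11}$$

**Lemma 3.**

1. *$v(\nu K_t)\le v(\nu)$, and $\|m(\nu K_t)\|_p\le C\big(m(\nu)+t^{2/\gamma}v(\nu)\big)$.*
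2. *The law of $v(\mu_1^r)$ is stochastically nondecreasing in $r$. Also $a(\lambda r)\le2\lambda a(r)$ for $\lambda\ge1$, $a(1)\ge c>0$, and $a(0+)=0$.*
3. *$b(r)\le Ca(r)$ for $r\le1$.*
4. *$a(rs)\le Ca(r)a(s)$ for $r,s\le1$.*

*Proof.* (1) Markov kernels contract total variation. For the second bound, (K4) lets us assume that $t=1$ and that the minimum defining $m(\nu)$ is attained at $0$. By Jensen's inequality and (K2), $\|\int|y|^2K_1(x,dy)\|_p\le C(1+|x|^2)$. Now integrate against $|\nu|$.

(2) Monotonicity follows from scaling and (1). The triangle inequality makes $a$ subadditive, which gives the bound on $a(\lambda r)$. By (K2), $|\mathbb EP(\mu_1^1)|=1$. Since $|P|^2\le vm$, we get $1\le a(1)b(1)\le Ca(1)$. Finally, for $r\le1$ and any $L>0$, (4) gives
$$\mathbb Ev(\mu_1^r)\le CL^{d/2}r^{\gamma/2}+CL^{-2}.$$
As $v(\mu_1^r)\le2$, this implies $a(0+)=0$.

(3) Apply (1) from time $\lambda^{-\gamma}$ to time $1$. By (11), $b(r)\le C\lambda^{-2}b(\lambda r)+Ca(\lambda r)$, with $C\ge1$ independent of $\lambda$. Hence
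$$\frac{b(r)}{a(r)}\le\frac{2C}{\lambda}\,\frac{b(\lambda r)}{a(\lambda r)}+2C\lambda .$$
Take $\lambda=4C$ and iterate, using that $b/a$ is bounded on $[1,\lambda]$.

(4) Decompose $\mu^r_1$ by (10) and evolve it for a further time $s^{-\gamma}$. Conditionally on $\mu_1^r$, the $L^p$ norm of the resulting total variation is at most
$$\int a(s|x-y|)\,d\pi\le Ca(s)\,w(\mu^r_1).$$
Thus $a(r(1+s^{-\gamma})^{-1/\gamma})\le Ca(r)a(s)$. The left side is at least $ca(rs)$. ∎

By Fekete's lemma and the bound $a(r)\ge cr$ for $r\le1$, there is $\zeta_p\in[0,p]$ such that
$$a_p(r)^p=r^{\zeta_p+o(1)}\quad(r\to0),\qquad a_p(r)^p\ge cr^{\zeta_p}\quad(r\le1). \tag{12}$$
This defines $\zeta_p$, with no reference to $\chi$. It is concave in $p$ by Hölder's inequality, and nondecreasing because $v(\mu_1^r)\le2$.

We will need a discrete form of (12). Fix $\tau>0$, $\lambda>1$ and a nonzero dipole $\nu_0$. Let $\nu_{j+1}$ be the image of $\nu_jK_{j\tau,(j+1)\tau}$ under $x\mapsto x/\lambda$. By (K1) and (K4), $v(\nu_j)$ has the law of $v(\nu_0K_{t_j})$, where $t_j=\tau\sum_{i<j}\lambda^{i\gamma}$. Therefore
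$$\mathbb E\,v(\nu_j)^p=\lambda^{-j\zeta_p+o(j)}. \tag{13}$$

The set
$$\mathcal B=\Big\{\nu\in\mathcal M:\int(1+|x|^2)\,d|\nu|\le1\Big\}$$
is sequentially compact for weak convergence. If $\nu_n\to\nu$ weakly in $\mathcal B$, then $v((\nu_n-\nu)*\varphi_\varepsilon)\to0$ for each $\varepsilon$.

Call $F:\mathcal M\to[0,\infty)$ a *gauge* if it is translation invariant, positively homogeneous of degree one, sequentially weakly continuous on $\mathcal B$, and zero only at $\nu=0$. A gauge need not be convex.

**Lemma 4.** *For every gauge $F$ and every $p\ge1$, we have $\|F(\mu_1^r)\|_p\asymp a_p(r)$ for $r\le1$, uniformly in the direction of the dipole.*

*Proof.* Compactness gives $F\le Cw$, so the upper bound follows from Lemma 3(3).

For the lower bound, note that $\nu-\nu*\varphi_\varepsilon$ is a mixture of dipoles of length at most $\varepsilon$, with total weight $v(\nu)$. Hence
$$\|v(\nu K_1)\|_p\le v(\nu*\varphi_\varepsilon)+a(\varepsilon)v(\nu).$$
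We claim that
$$v(\nu*\varphi_\varepsilon)\le\varepsilon w(\nu)+C_\varepsilon F(\nu)\qquad(\nu\in\mathcal M).$$
If not, after translation and normalization there are $\nu_n\in\mathcal B$ with $1\ge v(\nu_n*\varphi_\varepsilon)>\varepsilon+nF(\nu_n)$. Any weak limit point has $F=0$, so it is zero. Then $v(\nu_n*\varphi_\varepsilon)\to0$, a contradiction.

Apply both inequalities to $\nu=\mu_1^r$ on the time interval $[1,2]$:
$$ca(r)\le a(2^{-1/\gamma}r)\le C\big(\varepsilon+a(\varepsilon)\big)a(r)+C_\varepsilon\|F(\mu^r_1)\|_p .$$
For small $\varepsilon$ the first term on the right is absorbed. ∎

## 4. Structure functions

We prove that
$$S_p(z)\asymp a_p(|z|)^p\qquad(|z|\le1). \tag{14}$$
With (12), this gives (a), apart from the law for $S_2$, which is obtained in §5. Let $r=|z|$.

**Upper bound.** Since $\|\delta_x-\delta_y\|_\chi\le C|x-y|$, we have $\|\nu\|_\chi\le C(\rho v(\nu)+\rho^{-1}m(\nu))$ for all $\nu\in\mathcal M$ and $\rho>0$. Take $\rho=s^{1/\gamma}$. Lemma 3(1) and Minkowski's inequality in $L^{\max(p,2)/2}$ give
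$$\Big\|\Big(\int_0^s\|\nu K_t\|_\chi^2dt\Big)^{1/2}\Big\|_p\le Cs^{1/2}\big(\rho v(\nu)+\rho^{-1}m(\nu)\big).$$
We bound the contributions of three kinds of time interval to $\|U(\mu_0^r)\|_p$.

- The interval $[0,r^\gamma]$ contributes at most $Cr\le Ca(r)$.
- An interval $[s,2s]$ with $s=2^jr^\gamma\le1$ contributes at most $Cs^{1/2}\rho\,a(r/\rho)\le Cs^{1/2}a(r)$, by (11) and Lemma 3.
- The interval $[1,\infty)$ contributes at most $Ca(r)$, by (6) applied to $\mu_1^r$.

Summing and using (7) gives the upper bound.

**Lower bound.** We show that the translation invariant seminorm $F(\nu)=\mathbb EU(\nu)$ is a gauge. By (6) and the upper bound,
$$F(\nu)\le Cv(\nu*\varphi_\varepsilon)+Ca_1(\varepsilon)v(\nu).$$
Applied to differences, this gives weak continuity on $\mathcal B$.

If $F(\nu)=0$, then $\|\mathbb E\,\nu K_t\|_\chi=0$ for almost every $t$. Letting $t\to0$ gives $\|\nu\|_\chi=0$. As $\hat\chi$ is nonzero and analytic, it is positive on a dense set. Hence $\hat\nu=0$, and $F$ is a gauge.

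Finally, $\mathbb E[U(\mu_0^r)\mid W|_{[0,1]}]\ge F(\mu_1^r)$. Lemma 4 and (7) complete the proof of (14). ∎

## 5. Anomalous scaling: proof of (b)

For $\nu\in\mathcal M$ put
$$H(\nu)^2=-\iint|x-y|^\gamma\,\nu(dx)\nu(dy)=c\int|\hat\nu(k)|^2|k|^{-d-\gamma}dk .$$
This is a Hilbert norm. By (9) and dominated convergence, weak convergence in $\mathcal B$ implies convergence in $H$. So $H$ is a gauge.

Since $\nu$ has mass zero, the first identity in (3) gives the conservation law
$$\mathbb EH(\nu K_t)^2=H(\nu)^2. \tag{15}$$
By (K1), $H(\nu K_t)^2$ is a martingale. Lemma 4 gives $a_2(r)^2\asymp r^\gamma$, so $\zeta_2=\gamma$ and $S_2(z)\asymp|z|^\gamma$.

Define the defect
$$\Delta(\nu)=H(\nu)-\mathbb EH(\nu K_1)\ge0 .$$

**Lemma 5.** *$\Delta$ is a gauge.*

*Proof.* It is homogeneous and translation invariant. By (15), $|\Delta(\nu)-\Delta(\nu')|\le2H(\nu-\nu')$, which gives continuity.

Suppose that $\Delta(\nu)=0$. By (15), $H(\nu K_1)$ has variance zero. The martingale property then gives $H(\nu K_\tau)=H(\nu)$ almost surely, for each $\tau\le1$. This remains true under the equivalent measure $\mathbb Q$ of Lemma 2. As $\tau\to0$,
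$$\mathbb E_{\mathbb Q}H(\nu K_\tau-\Psi_*\nu)\le\sqrt2\int|\nu|(dx)\;\mathbb E_{\mathbb Q}\!\int K_\tau(x,dy)\,|y-\Psi(x)|^{\gamma/2}\longrightarrow0 .$$
Thus $H(\Psi_*\nu)=H(\nu)$ for every admissible $h$.

Let $L=s\,O^T\operatorname{diag}(1,-1,0,\dots,0)\,O$, with $s>0$ and $O\in O(d)$. Cutting off the stream function $sx_1x_2$ radially, and rotating, gives an admissible $h$ equal to $Lx$ near $0$. The time-one maps of $\rho h(x/\rho)$ are uniformly Lipschitz and converge pointwise to $e^L$ as $\rho\to\infty$. By dominated convergence, $H((e^L)_*\nu)^2=H(\nu)^2$.

Average this identity over $O$. With $d\omega$ the uniform probability measure on the sphere, we get
$$H(\nu)^2=H(\nu)^2\int\big|\operatorname{diag}(e^s,e^{-s},1,\dots,1)\,\omega\big|^\gamma d\omega .$$
The integral tends to infinity with $s$. Hence $\nu=0$. ∎

Let $\eta(t)=\mathbb EH(\mu^1_t)$. For $t\ge1$ and $r=t^{-1/\gamma}$, scaling gives
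$$\eta(t)=t^{1/2}\,\mathbb EH(\mu^r_1),\qquad \eta(t)-\eta(2t)=t^{1/2}\,\mathbb E\Delta(\mu_1^r).$$
By Lemmas 4 and 5, both quantities are comparable to $t^{1/2}a_1(r)$. Therefore
$$\eta(2t)\le(1-c)\,\eta(t)\qquad(t\ge1).$$
It follows that $a_1(r)\le Cr^{\gamma/2+c'}$ for some $c'>0$. Thus $\delta=\zeta_1-\gamma/2>0$.

For $p\ge2$, concavity gives
$$\zeta_p\le\zeta_2+(p-2)(\zeta_2-\zeta_1)=p\gamma/2-\delta(p-2).$$
The bound on the flatness follows from (a). ∎

## 6. The logarithmic bound: proof of (c)

Let $e$ be the first coordinate vector, and let $\mathcal T=\bigcup_{4\le s\le8}B(se,2)$. Choose $\phi\in C_c^\infty$ equal to $1$ near $\mathcal T$, odd in $x_1$ and even in the other coordinates. Put
$$\psi=4x_2\phi,\qquad h=(\partial_2\psi,-\partial_1\psi,0,\dots,0).$$
Then $h$ is admissible, commutes with the coordinate reflections, and equals $\pm4e$ on $\pm\mathcal T$.

Consider the chain in (13), with $\lambda=2$ and $\nu_0=\delta_{4e}-\delta_{-4e}$. Apply the change of measure of Lemma 2 independently on each of the first $j$ time blocks, and call the result $\mathbb Q_j$. Then $\mathbb E_{\mathbb Q_j}\nu_j$ is the evolution of $\nu_0$ under $j$ repetitions of the following step: run (8) for unit time, then halve the position.

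This process is symmetric under $x_1\mapsto-x_1$. By the reflection principle, $\mathbb E_{\mathbb Q_j}\nu_j(\{x_1>0\})$ equals the probability that the process started at $4e$ avoids $\{x_1=0\}$ during these $j$ steps.

Start (8) at $x\in B(4e,1)$. By the exponential martingale inequality, $Y_s$ stays within distance $1$ of $x+4se$ for $s\le1$ with probability at least $1-Ce^{-c/\tau}$. In that case it stays in $\mathcal T$, and halving returns it to $B(4e,1)$. For small $\tau$, Hölder's inequality now gives
$$(1-Ce^{-c/\tau})^j\le\mathbb E_{\mathbb Q_j}v(\nu_j)\le\|v(\nu_j)\|_p\,\exp\frac{jC_h}{(p-1)\tau}.$$
By (13), $\zeta_p\le C(pe^{-c/\tau}+1/\tau)$ for $p\ge2$, with constants independent of $p$ and $\tau$. For large $p$, take $\tau=c/\log p$. ∎

## 7. Saturation for ξ > 1: proof of (d)

Keep the field $h$ of §6. We prove that the kernels propagate at finite speed.

**Lemma 6.** *Let $\xi>1$. For small $\tau$ there is an event $G$, determined by $W|_{[0,\tau]}$ and of positive probability, with the following property. For each $x\in B(0,5)$, almost surely on $G$,*
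$$K_\tau\big(x,B(\Psi(x),1)\big)=1 .$$

This implies (d). Consider the chain of §6, and suppose that $G$ occurs in each of the first $j$ time blocks. Then the images of $\delta_{4e}$ and $\delta_{-4e}$ stay in $B(4e,1)$ and $B(-4e,1)$ respectively. The null sets that depend on $x$ are harmless, by independence and Fubini's theorem. Hence $\mathbb P(v(\nu_j)=2)\ge\mathbb P(G)^j$, and (13) gives
$$\zeta_p\le\log_2\big(1/\mathbb P(G)\big)\qquad\text{for all }p .$$

*Proof of Lemma 6.* We compare smooth flows dyadically, as in the sewing lemma of rough path theory. Put $\sigma=(\xi-1)/2>0$. Work under $\mathbb Q$, and rescale time to $[0,1]$. The driving field becomes $sh(x)+\sqrt\tau\,V(s,x)$, where $V$ has the original law of $W$.

Let $V_j$ be the part of $V$ with $|k|\le2^j$. For an interval $I=[I^-,I^+]$, let $\Phi^j_I$ be the flow map over $I$ of
$$dZ=h(Z)\,ds+\sqrt\tau\,V_j(ds,Z),$$
and let $\Psi_I$ be the flow map of $h$. Let $\mathcal D_j$ be the set of dyadic subintervals of $[0,1]$ of length $2^{-j}$.

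*Step 1: the event $G$.* The fields $\nabla V_j$, $\nabla^2V_j$ and $V_{j+1}-V_j$ have variances per unit time at most $C2^{j\gamma}$, $C2^{j(\gamma+2)}$ and $C2^{-j\xi}$, uniformly in $x$. Note that $2^{j\gamma}2^{-j}=2^{-2\sigma j}\le1$.

Apply BDG and Gronwall's inequality to the equations for the flows, their differences and their first two derivatives. For $I\in\mathcal D_j$, $i\in\{j,j+1\}$ and $q\ge2$, this gives the following bounds in $L^q(\mathbb Q)$, uniformly in $\tau\le1$:
$$\|\Phi^j_I(x)-\Psi_I(x)\|_q\le C\sqrt\tau\,2^{-j/2}(1+|x|),\qquad \|\Phi_I^{j+1}(x)-\Phi_I^j(x)\|_q\le C\sqrt\tau\,2^{-(1+\sigma)j},$$
$$\|\nabla\Phi^i_I(x)-\mathrm{Id}\|_q\le C2^{-\sigma j},\qquad\|\nabla^2\Phi^j_I(x)\|_q\le C2^{(1-\sigma)j}.$$

Let $B_j=B(0,5+j(1+\sup|h|))$. Let $G$ be the event that, for all $j\ge0$ and $I\in\mathcal D_j$, the following bounds hold on $B_j$:
$$|\Phi_I^j-\Psi_I|\le\tfrac12,\qquad|\nabla\Phi^j_I|\le1+\Lambda2^{-\sigma j/2},\qquad|\Phi^{j+1}_I-\Phi^j_I|\le\tau^{1/4}2^{-(1+\sigma/2)j}. \tag{16}$$
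The middle bound is in operator norm.

For $q>d$ and $\ell\le1$, Sobolev's inequality gives
$$\sup_{B_j}|g|^q\le C\ell^{-d}\int_{B_j+B(0,1)}\big(|g|^q+\ell^q|\nabla g|^q\big).$$
Use it with $\ell=2^{-j}$ for $g=\nabla\Phi_I^j-\mathrm{Id}$, and with $\ell=\sqrt\tau\,2^{-j}$ for the two differences. Markov's inequality and a union bound give
$$\mathbb Q(G^c)\le C\big(\Lambda^{-q}+\tau^{q/4-d/2}\big)\sum_j(1+j)^{d+q}\,2^{j(d+1-q\sigma/2)} .$$
Fix $q$ large, and then $\Lambda$ large. For all small $\tau$ we get $\mathbb Q(G)\ge1/2$, and hence $\mathbb P(G)>0$.

*Step 2: confinement.* Let $X$ solve (2) with $N=2^J$ and $X_0=x\in B(0,5)$, in rescaled time. Its equation differs from that of $\Phi^J$ by a noise of variance $O(2^{-J\xi})$ and a drift $O(2^{-J})$. As above,
$$\|X_{I^+}-\Phi_I^J(X_{I^-})\|_q\le C2^{-(1+\sigma)J}\qquad(I\in\mathcal D_J).$$
Let $\varepsilon_J$ be the maximum of $|X_{I^+}-\Phi_I^J(X_{I^-})|$ over $I\in\mathcal D_J$. Then $2^J\varepsilon_J\to0$ in probability.

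For $j<J$ define recursively
$$\varepsilon_j=(2+\Lambda2^{-\sigma j/2})\,\varepsilon_{j+1}+\tau^{1/4}2^{-(1+\sigma/2)j}.$$
Then $2^j\varepsilon_j\le C_\Lambda(2^J\varepsilon_J+\tau^{1/4})$. So for small $\tau$, all the $\varepsilon_j$ are at most $1/2$ on the event $G_J=G\cap\{2^J\varepsilon_J\le\tau^{1/4}\}$.

We claim that on $G_J$, for $j\le J$,
$$I\in\mathcal D_j,\quad X_{I^-}\in B_j\quad\Longrightarrow\quad|X_{I^+}-\Phi^j_I(X_{I^-})|\le\varepsilon_j .$$
This holds for $j=J$. Assume it for $j+1$, and split $I\in\mathcal D_j$ into halves $I_1,I_2$. By the hypothesis and the first bound in (16), the points $X_{I_1^+}$ and $\Phi^{j+1}_{I_1}(X_{I^-})$ lie in $B_{j+1}$ and differ by at most $\varepsilon_{j+1}$. The hypothesis on $I_2$ and the second bound in (16) then give
$$|X_{I^+}-\Phi^{j+1}_I(X_{I^-})|\le(2+\Lambda2^{-\sigma j/2})\,\varepsilon_{j+1}.$$
The third bound in (16) completes the induction.

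Taking $j=0$ shows that $|X_1-\Psi(x)|\le1$ on $G_J$. Therefore
$$\mathbb E_{\mathbb Q}\big[1_G\,K_\tau^{2^J}(x,B(\Psi(x),1)^c)\big]\to0 .$$
The complement of the ball is open, so weak convergence and Fatou's lemma finish the proof. ∎

## 8. No saturation for ξ ≤ 1: proof of (e)

We first show that any two kernels overlap almost surely. To do so we steer particles by greedy selection, an idea used for smooth flows in [20].

An *$n$-step in the unit direction $e$*, from the point $x$ at the integer time $j$, is defined as follows. Given $W$, draw $n$ independent points from $K_{j,j+1}(x,\cdot)$, and keep the one with the largest $e$-coordinate. Ties have probability zero, by (4). Different particles use independent draws.

Given $W$, the law of the kept point is at most $nK_{j,j+1}(x,\cdot)$. Hence, however the directions are chosen from the past, the position after $j$ steps from $x$ has a conditional law that is absolutely continuous with respect to $K_j(x,\cdot)$.

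Call the kept point minus the first sampled point the *gain*. By (K3) and (K4), the gain has all moments, bounded uniformly in $x$. Its mean is $c_ne$, where $c_n$ is nondecreasing in $n$ and independent of $x$ and $e$. Moreover,
$$c_2=\tfrac12\,\mathbb E|R^0_1\cdot e|>0 .$$

**Lemma 7.** *If $\xi=1$, then $c_n\to\infty$.*

*Proof.* Let $c_\infty=\lim c_n$. By monotone convergence, (K2) and scaling,
$$\mathbb E\sup\{y\cdot e:y\in\operatorname{supp}K_T(0,\cdot)\}=Tc_\infty .$$
Fix $n$ and $\varepsilon\in(0,1)$. Start two particles at $0$. Let both take $1$-steps until time $\lceil\varepsilon T\rceil$, and then $n$-steps in direction $e$ until the integer time $T$. Both end in the support of $K_T(0,\cdot)$. If $Z_j$ denotes their difference, the expectation of the larger $e$-coordinate gives
$$Tc_\infty\ge(T-\lceil\varepsilon T\rceil)\,c_n+\tfrac12\mathbb E|Z_T\cdot e| . \tag{17}$$

In the second phase $Z$ is a Markov chain. Its increment from $z$ is a copy of $R_1^z-z$ plus the difference of two gains. For $\xi=1$ the matrix $D$ is Lipschitz. So by (3), the increment has mean zero, covariance $2D(z)+O_n(1+|z|^{1/2})$, and fourth moment $O_n(1+|z|^2)$.

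The martingale problem for $D:\nabla^2$ is well posed from nonzero points, since $D$ is smooth away from $0$ and the solution never hits $0$. Also, $Z_{\lceil\varepsilon T\rceil}/T$ converges in law to $R^0_\varepsilon$, which is almost surely nonzero. The diffusion approximation theorem [21, §11.2], localized away from $0$, shows that $Z_T/T$ converges in law to $R_1^0$.

Letting $T\to\infty$ in (17) gives $c_\infty\ge(1-\varepsilon)c_n+c_2$. Hence $c_\infty\ge c_\infty+c_2$, which forces $c_\infty=\infty$. ∎

**Lemma 8.** *If $\xi\le1$, then for every $r$, almost surely $v(\mu_1^r)<2$.*

*Proof.* Let $T$ be a positive integer. Start two particles at points $X_0,Y_0$ at distance $rT^{1/\gamma}$, and put $Z=X-Y$. Let $Y$ take $1$-steps. Let $X$ take $n$-steps in the direction $-Z/|Z|$, or in any fixed direction if $Z=0$. By (3),
$$\mathbb E\big[|Z_{j+1}|^2\mid Z_j\big]\le|Z_j|^2-2c_n|Z_j|+C|Z_j|^\xi+C_n,$$
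where $C$ does not depend on $n$.

If $\xi<1$, take $n=2$. If $\xi=1$, take $n$ so large that $c_n\ge C$. In both cases the right side is at most $|Z_j|^2-c_n|Z_j|+C_n'$. Summing over $j<T$, we find a deterministic $j<T$ with
$$T^{-1/\gamma}\,\mathbb E|Z_j|\le\frac{r^2\,T^{1/\gamma-1}}{c_n}+C_n''\,T^{-1/\gamma}. \tag{18}$$
The right side can be made arbitrarily small. For $\xi<1$ we have $\gamma>1$, and we let $T\to\infty$. For $\xi=1$ we first take $n$ large, using Lemma 7.

Let $\Omega_0$ be the event that $K_{2T}(X_0,\cdot)$ and $K_{2T}(Y_0,\cdot)$ are mutually singular. On $\Omega_0$, choose a set that carries the first measure and is null for the second. By (K1) and absolute continuity, almost surely this set carries $K_{j,2T}(X_j,\cdot)$ and is null for $K_{j,2T}(Y_j,\cdot)$. Since $(X_j,Y_j)$ is independent of $K_{j,2T}$ and $2T-j\ge T$, we get
$$2\,\mathbb P(\Omega_0)\le\mathbb E\,a_1\big(T^{-1/\gamma}|Z_j|\big).$$
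By (18) and $a_1(0+)=0$, this can be made arbitrarily small. But $\mathbb P(\Omega_0)=\mathbb P(v(\mu_2^r)=2)$ does not depend on $T$ or $n$, so it is zero. Scaling gives the claim. ∎

*Proof of (e).* We combine this overlap with a Lyapunov function, as in Harris's ergodic theorem. Fix $q\ge1$. Let $\nu'$ be the image of $\nu K_1$ under $x\mapsto x/\lambda$. By Lemma 3(1), we can fix $\lambda\ge4$ such that
$$\|w(\nu')\|_{2q}\le v(\nu)+w(\nu)/\lambda .$$
For $p>q$ put $\mathcal L=v^{p-q}w^q$. We claim that if $p$ is large, then
$$\mathbb E\mathcal L(\nu')\le(2/\lambda)^q\,\mathcal L(\nu)\qquad\text{for all }\nu\in\mathcal M. \tag{19}$$

Normalize so that $v(\nu)=1$. By Cauchy–Schwarz,
$$\mathbb E\mathcal L(\nu')\le\big(\mathbb E\,v(\nu K_1)^{2(p-q)}\big)^{1/2}\,\big(1+w(\nu)/\lambda\big)^q .$$
If $w(\nu)\ge\lambda$, this gives (19), since $v(\nu K_1)\le1$.

Suppose that $w(\nu)\le\lambda$, and put $\rho=\sqrt{8\lambda}$. The probability measure $2\pi$ from (10) gives mass at least $1/2$ to $\{|x-y|\le\rho\}$. Let $\pi'$ be $2\pi$ conditioned on this set. Then
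$$v(\nu K_1)\le\int\Big(\tfrac12+\tfrac14v\big((\delta_x-\delta_y)K_1\big)\Big)d\pi' .$$
Jensen's inequality and Lemma 3(2) give
$$\mathbb E\,v(\nu K_1)^{2(p-q)}\le\mathbb E\big(\tfrac12+\tfrac14v(\mu_1^\rho)\big)^{2(p-q)} .$$
By Lemma 8, the right side is at most $\lambda^{-2q}$ for large $p$. Since $\mathcal L(\nu)\ge1$, this proves (19).

Iterate (19) along the chain in (13), with $\tau=1$. As $v^p\le\mathcal L$ and $2/\lambda\le\lambda^{-1/2}$, we get $\mathbb Ev(\nu_j)^p\le C\lambda^{-qj/2}$. Hence $\zeta_p\ge q/2$. Since $q$ was arbitrary, $\zeta_p\to\infty$.

Finally, choose $p$ with $\zeta_p>d$. Part (a) and Kolmogorov's criterion give a locally Hölder continuous version of $\theta$. ∎

## 9. The expansion at small ξ: proof of (f)

Fix $p\ge2$. In this section all constants are independent of $\xi\in(0,1]$.

Taking the trace in (1) at a unit vector, and in the definition of $\kappa_1$, gives
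$$d+\xi=(d-1)c_\xi\big(|S^{d-1}|/\xi+O(1)\big),\qquad 2\kappa_1d=(d-1)c_\xi|S^{d-1}|/\xi .$$
Thus $c_\xi\asymp\xi$ and $|A(x)-I|\le C\xi(1+|x|^2)$. The proofs above show that (4) and Lemma 3, including the convergence $a(0+)=0$, are uniform in $\xi\le1$. So is Lemma 4, for any gauge that does not depend on $\xi$.

**Step 1: the flow is close to heat flow.** For fixed $t$, $k$ and $q$,
$$\sup_{\nu\in\mathcal B}\big\|\widehat{\nu K_t}(k)-\hat\nu(k)e^{-t|k|^2/2}\big\|_q\to0\qquad(\xi\to0). \tag{20}$$
Indeed, by (K2), the mean of $\widehat{\delta_xK_t}(k)$ tends to $e^{ik\cdot x-t|k|^2/2}$, locally uniformly in $x$. Its mean square modulus is $\mathbb Ee^{ik\cdot R_t^0}$. The vector $R^0_t$ is isotropic, and $|R_t^0|^\gamma/(\gamma^2t)$ has the Gamma law with parameter $d/\gamma$. So this mean square tends to $e^{-t|k|^2}$, and the variance tends to zero. The variables are bounded by $1$ and $\mathcal B$ is tight, so integration against $\nu$ gives (20).

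**Step 2: the increment of the dipole moment.** Define the matrix
$$\Gamma(\nu)=\int_0^1\!\!\int|\hat\nu(k)|^2e^{-t|k|^2}\,\Pi_k\,|k|^{-d}\,dk\,dt ,$$
and put $\Theta=P(\nu K_1)-P(\nu)$. We claim that, uniformly in $\nu\in\mathcal B$,
$$\mathbb E\Theta=0,\qquad\|\Theta\|_q\le C\sqrt\xi,\qquad\mathbb E\,\Theta\otimes\Theta=c_\xi\big(\Gamma(\nu)+o(1)\big). \tag{21}$$

We have $\Theta=\int_0^1\!\int(\nu K_t)(dx)\,W(dt,x)$, because by (2) both sides have the same conditional expectation given each $W^N$. The bracket of this stochastic integral is
$$c_\xi\int_0^1\!\!\int|\widehat{\nu K_t}(k)|^2\,\Pi_k\,|k|^{-d-\xi}\,dk\,dt . \tag{22}$$
The region $|k|\le1$ is controlled by (9) and Lemma 3(1).

For high frequencies, use $|\widehat{\delta_xK_t}|\le1$ when $|k|\le t^{-1/\gamma}$, and (4) otherwise. For $L\ge1$ and $t\le1$ this gives
$$\mathbb E\int_{|k|>L}|\widehat{\delta_xK_t}(k)|^2|k|^{-d}dk\le C\log\big(1+(tL)^{-d}\big).$$
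By convexity, the same bound holds for every initial measure of total variation at most one. Its integral over $t\in[0,1]$ is finite, and it tends to zero as $L\to\infty$.

Taking $L=1$ and using (5), we see that (22) is $O(\xi)$ in every $L^q$. BDG gives the second claim in (21). The third follows from (20), by dominated convergence on $|k|\le L$ and then $L\to\infty$.

Let $g(y)=|y|^p$. Taylor's formula, (21), homogeneity and (K4) give, uniformly in $\nu\in\mathcal M$,
$$\mathbb E|P(\nu K_1)|^p=|P(\nu)|^p+\tfrac12c_\xi\,\nabla^2g(P(\nu)):\Gamma(\nu)+o(\xi)\,w(\nu)^p. \tag{23}$$

**Step 3: the shape of an evolved dipole.** Write $\mu=\mu_1^r$ and $P=P(\mu)$. We claim that for fixed $k$, as $\xi$ and $r$ both tend to zero,
$$\big\|\,|\hat\mu(k)|-|k\cdot P|\,e^{-|k|^2/2}\big\|_p=o(1)\,a(r). \tag{24}$$

Fix $s\in(0,1)$, let $r\le s$, and put $\nu=\mu^r_s$. By (11) and Lemma 3,
$$\|w(\nu)\|_p\le C_s\,a(r),\qquad\|m(\nu)\|_p\le C\sqrt s\,a(r),\qquad \|P\|_p\le Ca(r).$$
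Condition on $\nu$, and use (K4), (20) and the bound on (22). Up to errors $o(1)a(r)$ in $L^p$, we obtain $|\hat\mu(k)|=|\hat\nu(k)|e^{-(1-s)|k|^2/2}$ and $P=P(\nu)$. Taylor's formula gives
$$\big||\hat\nu(k)|-|k\cdot P(\nu)|\big|\le|k|^2m(\nu).$$
So the left side of (24) is at most $(C_k\sqrt s+o(1))\,a(r)$. As $s$ is arbitrary, (24) follows.

Both terms in (24) have $L^p$ norm at most $C\min(1,|k|)\,a(r)$. The spherical average of $(\omega\cdot P)^2\Pi_\omega$ is $\big((d+1)|P|^2I-2P\otimes P\big)/(d(d+2))$. Dominated convergence therefore gives
$$\big\|\Gamma(\mu)-\alpha\big((d+1)|P|^2I-2P\otimes P\big)\big\|_{p/2}=o(1)\,a(r)^2,\qquad\alpha=\frac{|S^{d-1}|\log2}{2d(d+2)} . \tag{25}$$
The functional $(\operatorname{tr}\Gamma)^{1/2}$ is a gauge that does not depend on $\xi$. By Lemma 4 and (25), $\|P\|_p\asymp a(r)$ for small $\xi$ and $r$.

**Step 4: conclusion.** A direct computation gives
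$$\nabla^2g(P):\big((d+1)|P|^2I-2P\otimes P\big)=(d-1)\,p(p+d)\,|P|^p .$$
Apply (23) to $\nu=\mu_1^r$. Use (25), Hölder's inequality and $(d-1)c_\xi|S^{d-1}|=\xi d+o(\xi)$. As $\xi,r\to0$,
$$\frac{\mathbb E|P(\mu^r_2)|^p}{\mathbb E|P(\mu_1^r)|^p}=1+\xi\Big(\frac{p(p+d)\log2}{4(d+2)}+o(1)\Big).$$
By scaling, the numerator equals $2^{p/\gamma}\,\mathbb E|P(\mu_1^{r'})|^p$, where $r'=2^{-1/\gamma}r$. Iterate, and use $\|P(\mu^r_1)\|_p\asymp a(r)$ together with (12). This gives
$$\frac{p-\zeta_p}{\gamma}=\frac{p(p+d)}{4(d+2)}\,\xi+o(\xi).$$
Hence
$$\zeta_p=p-\frac{p(p+d)}{2(d+2)}\,\xi+o(\xi)=\frac p2(2-\xi)-\frac{p(p-2)}{2(d+2)}\,\xi+o(\xi).$$
This completes the proof of the Theorem. ∎
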